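\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}\def\PP{\mathbb{P}}
\def\lin{\operatorname{lin}}\def\conv{\operatorname{conv}}
\def\GL{\operatorname{GL}}

\begin{document}

\title[Resolutions with bounded discrepancies]
{Resolving toric and quotient singularities with bounded discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E15, 14M25, 14B05, 52B20}

\begin{abstract}
Let $X$ be a $\QQ$-Gorenstein toric variety of dimension $n$, or the quotient of $\CC^n$ by a finite linear group. We show that $X$ has a resolution whose discrepancies are bounded in terms of $n$ alone. The underlying combinatorial result says that every rational cone has a unimodular triangulation by vectors whose length, measured against the generators of the cone, is bounded in terms of the dimension. For $n\geq 4$, the earlier bounds grow with the multiplicity of the cone.
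\end{abstract}
\maketitle

\section{Introduction}

We study resolutions of toric varieties and of quotients $\CC^n/G$ by finite linear groups. A \emph{resolution} of $X$ is a proper birational morphism $f\colon Y\to X$ from a smooth variety. If $K_X$ is $\QQ$-Cartier, the \emph{log discrepancies} $a(E)$ of the exceptional divisors are defined by
$$
K_Y\ =\ f^*K_X+\sum_E\,(a(E)-1)\,E.
$$
In the best case they are at most one, as for crepant resolutions. Such resolutions rarely exist, and one may ask how large the numbers $a(E)$ have to be. Can they be bounded in terms of the dimension, however large the group is?

For toric varieties this is the problem of triangulating cones by short vectors. Given a cone $\sigma\subseteq\RR^n$ with primitive generators $v_1,\ldots,v_r$, one looks for a \emph{regular}, i.e.\ unimodular, subdivision whose generators lie in
$$
C\cdot\conv(0,v_1,\ldots,v_r)
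$$
with $C$ small. For $n\leq 3$ the Hilbert basis of $\sigma$ suffices~\cite{Se,AgMu,BoGo}, but from dimension four on it does not~\cite{BoGo}. Bruns and Gubeladze~\cite{BrGu} showed that $\sigma$ can be \emph{covered} by regular cones with $C$ depending only on $n$. For subdivisions of a simplicial cone of multiplicity $\mu$, their bound is exponential in $\mu$. Bruns and von Thaden~\cite{BrTh} lowered it to one that is exponential in $(\log\mu)^2$, and von Thaden~\cite{Th} to one that is polynomial in $\mu$ for fixed $n$. To our knowledge, it has been open for every $n\geq 4$ whether the dependence on $\mu$ can be removed.

Our first result, Theorem~\ref{thm:main} with Corollary~\ref{cor:toric}, removes it: in every dimension there is one constant $C(n)$ that works for all cones. The usual procedures lower the multiplicity step by step and lengthen the vectors each time. We count instead how many independent integral linear forms take bounded values on the generators of a cone. This number is at most $n$, so it has to be raised only $n$ times. Section~\ref{sec:marked} provides the tools, Section~\ref{sec:thin} reduces the gain of one form to Proposition~\ref{prop:core}, and Section~\ref{sec:core} proves that proposition. Its main ingredient, Construction~\ref{con:dissection}, extends an idea from the triangulations of dilated empty tetrahedra by Kantor and Sarkaria~\cite{KaSa} and by Santos and Ziegler~\cite{SaZi}.

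Our second result concerns arbitrary finite groups $G\subseteq\GL(n)$. In Theorem~\ref{thm:quot} we show that $\CC^n/G$ has a resolution with log discrepancies bounded in terms of $n$. Here a toric modification brings the orders of the isotropy groups down to Jordan's bound, and only finitely many types of singularities remain. Both results are proved in Section~\ref{sec:res}.

\section{Marked complexes}
\label{sec:marked}

In this section we fix the language and prove three auxiliary statements.

\subsection{The setting}
A \emph{complex} is a finite conical polyhedral complex with integral structure~\cite[Ch.~II]{KKMS}. Thus each cone $\sigma$ has a lattice $N_\sigma$ in its linear hull $\lin(\sigma)$, and $N_\tau=N_\sigma\cap\lin(\tau)$ for its faces $\tau$. Fans are the basic examples. For stellar, pulling and coherent subdivisions see~\cite{DRS}.

\begin{definition}
A \emph{marked} complex $\Sigma$ is a complex of simplicial cones with a nonzero lattice vector chosen on each ray. These \emph{generators} need not be primitive. The \emph{multiplicity} of a cone $\sigma$ is the index in $N_\sigma$ of the group spanned by its generators, and $\Sigma$ is \emph{regular} if all multiplicities are one.

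The \emph{coordinates} of $x\in\sigma$ are its coefficients with respect to the generators of $\sigma$. Their sum is the \emph{height} of $x$. We call $x$ \emph{tame} if its coordinates are integers.
\end{definition}

Subdivisions of marked complexes are again assumed to be marked. The \emph{height} of a subdivision $\Sigma'$ of $\Sigma$ is the largest height, with respect to $\Sigma$, of a generator of $\Sigma'$. We say that $\Sigma'$ is \emph{tame on} a subset of $|\Sigma|$ if all its generators in that subset are tame for $\Sigma$. Under composition of subdivisions, heights at most multiply. If $\Sigma'$ is tame on $\tau\in\Sigma$ and a subdivision of $\Sigma'$ is tame on $\tau$, then so is the composition.

\subsection{Auxiliary statements}
The first lemma allows us to subdivide the pieces of a dissection independently, as long as we are tame where they meet.

\begin{lemma}
\label{lem:glue}
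Let $\Sigma$ be a marked complex of dimension at most $n$. Let $\Phi_1,\ldots,\Phi_r$ be marked complexes whose supports cover $|\Sigma|$, whose cones lie in cones of $\Sigma$, and whose generators have height at most $C$. Call a cone of $\Phi_i$ tame if its generators are tame for $\Sigma$. Assume that for $i\neq k$ every point of $|\Phi_i|\cap|\Phi_k|$ lies in a tame cone of $\Phi_i$.

Then $\Sigma$ has a subdivision that is tame on all tame cones and restricts to a subdivision of height at most $C'$ of each $\Phi_i$. The number $C'$ depends only on $n$ and~$C$.
\end{lemma}

\begin{proof}
In the coordinates of a cone of $\Sigma$, a tame cone is given by linear equations and inequalities with integer coefficients of absolute value at most some $B=B(n,C)$. Cut every cone of $\Sigma$ by all hyperplanes with such coefficients; this is compatible with passing to faces. Mark each resulting ray by its shortest tame vector and subdivide barycentrically, using sums of these vectors. We obtain a subdivision $\Xi$ with tame generators of height bounded in terms of $n$ and $B$. Every tame cone is a union of cones of $\Xi$, and we use $\Xi$ on the union of the tame cones.

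The relative interior of any other cone $\tau\in\Phi_i$ meets neither a tame cone nor $|\Phi_k|$ for $k\neq i$. In the order of increasing dimension, we replace each such $\tau$ by the cone over its already subdivided boundary, with the sum of its generators as apex.

The apices have height at most $n$ for $\Phi_i$. Any other generator in $|\Phi_i|$ lies in a tame cone of $\Phi_i$. The generators of that cone have height at least one for $\Sigma$, so there the height for $\Phi_i$ is at most the height for $\Sigma$.
\end{proof}

\begin{lemma}
\label{lem:stellar}
A marked complex of dimension at most $n$ with all multiplicities at most $\mu$ has a regular subdivision of height at most $n^{\mu-1}$.
\end{lemma}

\begin{proof}
This is the standard procedure. As long as there is a nonzero lattice vector with coordinates in $[0,1)$, subdivide stellarly at it and take it as a generator. Each maximal cone containing it is replaced by cones of smaller multiplicity. Thus each maximal cone of the result arises by at most $\mu-1$ replacements, each of height at most $n$.
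\end{proof}

The next lemma supplies the first linear form. Its proof is a compactness argument for closed subgroups of a torus, in the manner of Lawrence~\cite{La}.

\begin{lemma}
\label{lem:first}
For each $n$ there is a number $w$ with the following property. If $v_1,\ldots,v_n$ are independent vectors in a lattice $N$ of rank $n$ and $\conv(0,v_1,\ldots,v_n)$ has no interior lattice point, then there is $0\neq h\in N^*$ with $0\leq h(v_i)\leq w$ for all~$i$.
\end{lemma}

\begin{proof}
Take the $v_i$ as standard basis and suppose that $N_k\supseteq\ZZ^n$ is a counterexample for $w=k$. After passing to a subsequence, each $m\in\ZZ^n$ lies in almost all or in only finitely many $N_k^*$. The vectors of the first kind form a group $M$. The Haar probability measure of $N_k/\ZZ^n\subseteq\RR^n/\ZZ^n$ has the indicator function of $N_k^*$ as its Fourier transform. These measures therefore converge weakly to the Haar measure of the annihilator $H$ of $M$.

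The open standard simplex has measure zero for all $k$, so it is disjoint from $H$. Hence the subspace $M^\perp\subseteq\RR^n$ misses the open positive orthant. By Gordan's theorem of the alternative, $M$ contains a nonzero vector with nonnegative entries. It lies in $N_k^*$ for all large $k$, a contradiction.
\end{proof}

\section{Thin cones}
\label{sec:thin}

Here we state the key proposition, which concerns a single cone, and explain how to apply it to a fan.

\subsection{Vertical cones and cores}
\label{subsec:setting}
Fix $n$. Throughout Sections~\ref{sec:thin} and~\ref{sec:core} we are given a lattice $N$ of rank at most $n$, a homomorphism and a linear form
$$
\pi\colon N\to\ZZ^n\quad\text{with}\quad W:=\ker(\pi_\RR)\neq 0,
\qquad\qquad h\in N^*\cap W^\perp,
$$
and a marked fan in $N$ whose generators $v$ satisfy $\|\pi(v)\|_\infty\leq w$ and $0\leq h(v)\leq w$. A quantity is called \emph{bounded} if it is bounded by a function of $n$ and $w$. All statements are asserted for every $w$. We may therefore pass to a subdivision of bounded height, and do so a bounded number of times.

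\begin{definition}
Let $\tau$ be a marked cone and put $\tau_0:=\tau\cap\ker(h)$.
\begin{enumerate}
\item The \emph{depth} of $\tau$ is $\dim\tau-\dim\tau_0$.
\item We call $\tau$ \emph{vertical} if $W\subseteq\lin(\tau)$, and a \emph{core} if moreover no proper face of $\tau$ is vertical.
\item A vertical cone $\tau$ is \emph{thin} if some $m\in N_\tau^*$ takes bounded values on its generators, vanishes on $\tau_0$, and does not vanish on $W$.
\end{enumerate}
\end{definition}

Cones of full dimension are vertical. An intersection of vertical faces of a simplicial cone is vertical, so every vertical cone has exactly one core among its faces. A cone of full dimension is a core if and only if none of its coordinate functions lies in $W^\perp$. When dealing with a single vertical cone $\tau$, we may replace $N$ by $N_\tau$ without changing $W$.

\begin{remark}
\label{rem:cramer}
Let $\tau$ be vertical. If a linear form on $\lin(\tau)$ vanishes on $W$ and takes bounded integer values on the generators, then a bounded positive multiple of it lies in $N_\tau^*$. Indeed, it is a linear combination of the components of $\pi$, and by Cramer's rule the coefficients can be chosen with a bounded common denominator.
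\end{remark}

\begin{lemma}
\label{lem:thin}
Let $\sigma$ be a vertical cone.
\begin{enumerate}
\item Let $\sigma'\subseteq\sigma$ be a marked cone of the same dimension with generators of bounded height. Then its depth is at least that of $\sigma$, and it is thin if $\sigma$ is.
\item If $\sigma$ has a thin vertical face $\tau$, then $\sigma$ is thin.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from $\sigma'_0\subseteq\sigma_0$. For the second, extend the form $m\in N_\tau^*$ by zero on the generators $v_i\notin\tau$. Their coordinate functions $x_i$ vanish on $W$, so by Remark~\ref{rem:cramer} all $Dx_i$ are integral for a bounded $D>0$. For $u\in N_\sigma$ we have $Du-\sum Dx_i(u)v_i\in N_\tau$. Hence $Dm$ is integral, and it has the required properties.
\end{proof}

\begin{proposition}
\label{prop:core}
Every core $\rho$ of positive depth has a subdivision of bounded height that is tame on the relative boundary $\partial\rho$ and in which all maximal cones of the same depth as $\rho$ are thin.
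\end{proposition}

We call such a subdivision \emph{good}. The proof is an induction on the depth, and it uses the next two lemmas.

\subsection{From cores to fans}
In this subsection, $\Sigma$ is a marked fan in $N$ whose maximal cones have full dimension.

\begin{lemma}
\label{lem:join}
For each core $\rho\in\Sigma$, let $\Phi_\rho$ be a subdivision of $\rho$ of height at most $C$ that is tame on $\partial\rho$.
\begin{enumerate}
\item There is a subdivision $\Sigma'$ of $\Sigma$ that refines all $\Phi_\rho$ and is tame on all non-vertical cones. Its height is bounded in terms of $n$ and $C$ only.
\item Assume that $C$ is bounded, and let $\sigma\in\Sigma$ be a maximal cone with core $\rho$ such that $\Phi_\rho$ is good. Then all maximal cones of $\Sigma'$ that lie in $\sigma$ and have the same depth as $\sigma$ are thin.
\end{enumerate}
\end{lemma}

\begin{proof}
Write each maximal cone containing $\rho$ as $\rho+\nu$, where $\nu$ is the opposite face. The cones $\varphi+\nu$ with $\varphi\in\Phi_\rho$ and their faces form a marked fan $\Psi_\rho$. A non-vertical face of $\rho+\nu$ meets $\rho$ in a proper face, so $\Psi_\rho$ is tame on it. Maximal cones with different cores meet in non-vertical faces. Thus Lemma~\ref{lem:glue} applies to the fans $\Psi_\rho$ and gives~(1).

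A cone $\sigma'$ as in~(2) lies, with bounded height, in a maximal cone $\varphi+\nu\subseteq\sigma$ of $\Psi_\rho$. By Lemma~\ref{lem:thin}(1), the three cones $\sigma'$, $\varphi+\nu$ and $\sigma$ have the same depth. So $\varphi$ has the depth of $\rho$ and is thin. By Lemma~\ref{lem:thin}, also $\varphi+\nu$ and $\sigma'$ are thin.
\end{proof}

The last assertion of the following lemma will let us confine the cones of large depth to a half-space, which we then discard.

\begin{lemma}
\label{lem:depth}
Assume that Proposition~\ref{prop:core} holds for cores of depth at most $j$, and that no vertical cone of $\Sigma$ lies in $\ker(h)$. Let $f\in N^*$ satisfy $|f(v)|\leq w$ and
\begin{equation}
\label{eq:sign}
h(v)>0\ \Longrightarrow\ f(v)<0
\end{equation}
for all generators $v$. Then $\Sigma$ has a subdivision of bounded height that is tame on all non-vertical cones and whose maximal cones of depth at most $j$ are thin. It can be chosen such that its generators satisfy~\eqref{eq:sign}.
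\end{lemma}

\begin{proof}
We proceed in rounds $i=1,\ldots,j$. At the start of round $i$, the maximal cones of depth less than $i$ are thin. The hypotheses will be preserved in each round, with a larger $w$.

Let $K$ be a positive integer. Let $\Sigma_K$ arise from $\Sigma$ by replacing each generator $g\in\ker(h)$ by $g/K$ and adjoining these vectors to the lattice. The form $h$ remains integral. Consider a core $\rho\in\Sigma$ of depth at most $i$. By Remark~\ref{rem:cramer} there is a homomorphism $\pi_\rho\colon N_\rho\to\ZZ^n$ with bounded values on the generators and with real kernel
$$
W_\rho\ :=\ W+\lin(\rho_0).
$$
It is integral on $N_\rho+\sum_{g\in\rho_0}\ZZ\, g/K$, and its values on the generators do not depend on $K$. As $W\subseteq W_\rho$, the cone $\rho$ is a core for $\pi_\rho$ too. Applying Proposition~\ref{prop:core} to $\pi_\rho$ and this lattice, we obtain a subdivision $\Phi_\rho$ whose height for $\Sigma_K$ is bounded \emph{independently of $K$}. We leave the other cores undivided. Lemma~\ref{lem:join}(1) gives a subdivision $\Sigma'$ of $\Sigma_K$ of height at most $C$, where $C$ is a bounded integer independent of $K$.

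Let $v$ be a generator of $\Sigma'$ with $h(v)>0$. Then $h(v)\geq 1$, so the coordinates of $v$ at the generators outside $\ker(h)$ add up to at least $1/w$. Consequently
$$
f(v)\ \leq\ -\frac1w+\frac{Cw}{K}.
$$
We choose $K:=Cw^2+1$, which gives~\eqref{eq:sign}, and multiply all generators of $\Sigma'$ and of the $\Phi_\rho$ by $K$. Then $\Sigma'$ is a subdivision of $\Sigma$ of bounded height in the original lattice, tame on the non-vertical cones.

A form that vanishes on $\lin(\rho_0)$ but not on $W_\rho$ does not vanish on $W$. Hence the $\Phi_\rho$ are good for $\pi$. The core of a maximal cone $\sigma$ of depth $i$ has depth at most $i$. So, as in Lemma~\ref{lem:join}(2), the maximal cones of $\Sigma'$ of depth $i$ in $\sigma$ are thin. Every other maximal cone of $\Sigma'$ of depth at most $i$ lies in a maximal cone of $\Sigma$ of depth less than $i$, and is thin by Lemma~\ref{lem:thin}(1).
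\end{proof}

\section{Subdividing a core}
\label{sec:core}

This section is devoted to the proof of Proposition~\ref{prop:core}. We may assume that $N=N_\rho$. We are also free to multiply the generators of $\rho$ by bounded positive integers, since this is a tame subdivision of bounded height.

\subsection{Split cores}
A core $\rho$ is \emph{split of type $a$} if its generators outside $\rho_0$ form two nonempty sets $\{u_1,\ldots,u_a\}$ and $\{v_1,\ldots,v_b\}$ with the following property: there are $p,q\in W^\perp$ such that $p$ is positive on the $u_i$, $q$ is positive on the $v_i$, and each of them vanishes on all other generators.

This is a condition on the bounded matrix of values of $\pi$, so $p$ and $q$ can be chosen with bounded integer values. After rescaling the generators and the two forms we have
$$
p\ =\ x_1+\cdots+x_a,\qquad q\ =\ y_1+\cdots+y_b,
$$
where $x_i$ and $y_i$ are the coordinates belonging to $u_i$ and $v_i$. No coordinate lies in $W^\perp$, so $a,b\geq 2$.

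\begin{construction}
\label{con:dissection}
Let $\rho$ be split as above and put $\mu:=\min(p,q)$. We write $[\,\cdot\,]$ for the indicator of a condition. For $1\leq s,t\leq b$ define
\begin{align*}
\theta_i^t\ &:=\ \frac{i\mu}{b}+[i\geq t]\,(p-\mu) && (0\leq i\leq b),\\
\eta_i^s\ &:=\ \frac{\mu}{b}+[i=s]\,(q-\mu) && (1\leq i<b).
\end{align*}
The \emph{piece} $Q_{st}$ is defined by the nonnegativity of all coordinates of $\rho$ together with
$$
\theta^t_{s-1}\leq x_1\leq\theta^t_s,\qquad
y_i\leq\eta_i^s\ \text{ for } i<t,\qquad
y_t\geq\eta_t^s\ \text{ if } t<b.
$$
It is the union of two convex cones, its \emph{halves}
$$
Q_{st}^+\ :=\ Q_{st}\cap\{p\geq q\},\qquad Q_{st}^-\ :=\ Q_{st}\cap\{p\leq q\},
$$
which meet in $F_{st}:=Q_{st}\cap\{p=q\}$. The \emph{extension} $\widetilde Q_{st}^+$ is the convex cone defined by the same inequalities as $Q_{st}$, with $q$ in place of $\mu$. The extension $\widetilde Q_{st}^-$ is defined with $p$ in place of $\mu$. Thus
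$$
Q_{st}^+=\widetilde Q_{st}^+\cap\{p\geq q\},\qquad
Q_{st}^-=\widetilde Q_{st}^-\cap\{p\leq q\}.
$$
A \emph{wall} of a piece or an extension is the subset where one of its defining inequalities is an equality.
\end{construction}

All inequalities are strict at some point of $F_{st}$. So both halves have full dimension, and $F_{st}$ is a common facet. On a half or an extension, each inequality compares a coordinate with a combination of $p$ and $q$. It follows that \emph{no vertical cone lies in a wall}.

\begin{lemma}
\label{lem:pieces}
The pieces have the following properties.
\begin{enumerate}
\item They cover $\rho$, and a point of two different pieces lies in a wall of each.
\item Every extremal ray of $\widetilde Q^+_{st}$ with $q>0$ satisfies $p<q$. Every extremal ray of $\widetilde Q^-_{st}$ with $p>0$ satisfies $q<p$.
\item For $s\neq t$, the half $Q^+_{st}$ is generated by $F_{st}$ and at most $a-1$ of the $u_i$. The half $Q^-_{ss}$ is generated by $F_{ss}$ and $v_s$.
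\end{enumerate}
\end{lemma}

\begin{proof}
(1) Where $p\geq q$, the $\eta_i^s$ do not depend on $s$. There the conditions on $y$ dissect the region according to $t$, and each part is dissected according to $s$ by $0=\theta_0^t\leq\cdots\leq\theta_b^t=p$. Where $p\leq q$, the $\theta_i^t$ do not depend on $t$, and we dissect first according to $s$ and then according to $t$.

(2) The polyhedron $\widetilde Q^+_{st}\cap\{q=1\}$ is the product of $\rho_0$, a polytope in the variables $y$, and a polyhedron in the variables $x$. With $r:=x_2+\cdots+x_a$, the last factor is given by $x\geq 0$ and
$$
\begin{array}{ll}
(s-1)/b\leq x_1\leq s/b & \text{if } s<t,\\[2pt]
x_1\geq (s-1)/b,\quad r\geq 1-s/b & \text{if } s=t,\\[2pt]
1-s/b\leq r\leq 1-(s-1)/b & \text{if } s>t.
\end{array}
$$
In all three cases its vertices have $p=x_1+r\leq 1-1/b$.

Now consider the factor in the variables $y$ of $\widetilde Q^-_{st}\cap\{p=1\}$. Apart from $y\geq 0$, an inequality with index $i\neq s$ compares $y_i$ with $1/b$. The inequality with index $s$, if present, compares $q-y_s$ with $1-1/b$. In that case $y_s$ occurs only in $y_s\geq 0$, so it vanishes at every vertex. A vertex at which the inequality with index $s$ is an equality therefore has $q=1-1/b$. At any other vertex we have $y_b=0$ and $y_i\in\{0,1/b\}$ for $i<b$, so $q\leq 1-1/b$.

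(3) By (2), the cone $Q^+_{st}$ is generated by $F_{st}$ and its face $q=0$. On this face, $x_1=0$ holds if $s<t$, and $x_1=p$ holds if $s>t$. So the face is generated by $\rho_0\subseteq F_{st}$ together with $u_2,\ldots,u_a$, respectively $u_1$. Likewise, $Q^-_{ss}$ is generated by $F_{ss}$ and its face $p=0$, on which $y_s=q$.
\end{proof}

We call the half described in Lemma~\ref{lem:pieces}(3) the \emph{passive} half of its piece, and the other one the \emph{active} half.

\begin{example}
The cyclic quotient singularity $\frac1r(1,-1,c,-c)$, with $c$ prime to $r$, belongs to the cone over an empty tetrahedron. For $\pi=(p,q,0,0)$ and $h=p+q$, this cone is a split core with $a=b=2$. The hyperplane $p=q$ cuts the tetrahedron in a parallelogram, and the four facets $F_{st}$ divide it like a $2\times 2$ checkerboard. Over the two fields of one colour, the active half is the cone over a triangular prism containing the edge $[u_1,u_2]$. Over the other two fields it contains $[v_1,v_2]$. The passive halves are cones over pyramids. Thus each of the two edges can be joined to lattice points in its own fields, without interference from the other edge.
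\qed
\end{example}

\subsection{The induction}
Let $\rho$ be a core of depth $j\geq 1$, and assume that Proposition~\ref{prop:core} holds for smaller depths. Then $j\geq 2$, since otherwise $\rho_0$ would be a facet spanning $\ker(h)\supseteq W$. The face $\rho_0$ is not vertical, so every vertical cone inside $\rho$ has positive depth. Put
$$
V\ :=\ W^\perp\cap\rho_0^\perp.
$$

\smallskip
\textit{Step 1: the case $V=\RR h$.}
We rescale the $j$ generators outside $\rho_0$ so that $h$ takes the same value $e$ on them, and we denote their coordinates by $y=(y_1,\ldots,y_j)$. Let $L$ be the image of $N\cap\{h=e\}$ under $y$. It is an affine lattice in the hyperplane $\sum y_i=1$, and it contains the vertices of the standard simplex $\Delta$.

Lift each point of $L$ in the relative interior of $\Delta$ to a vector of $N$ whose remaining coordinates lie in $(0,1]$. The lifts are interior to $\rho$ and have height at most $n$. Give each lift the weight
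$$
\omega(y)\ :=\ y_1^2+\cdots+y_j^2-1,
$$
and give the generators of $\rho$ the weight zero. Take the coherent subdivision of $\rho$ defined by these weighted vectors, triangulate it without new rays, and mark it by these vectors. The boundary $\partial\rho$ is unchanged. For each maximal cone $\sigma$ there is a linear form $\ell$ that is at most the weight on all our vectors, with equality on the generators of $\sigma$.

Let $\sigma$ have depth $j$. Then it contains $\rho_0$, so $\ell$ depends only on $y$. The other generators of $\sigma$ project to the vertices of a simplex $\Delta'\subseteq\Delta$ of dimension $j-1$. By strict convexity, $\omega<\ell$ in the interior of $\Delta'$, which therefore contains no point of $L$. Khinchine's flatness theorem, see~\cite{KaLo}, says that the lattice width of a convex body without interior lattice points is bounded in terms of the dimension. So some nonconstant affine function $m$ is integral on $L$ and bounded on $\Delta'$.

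Regard $m$ as a linear form in $y$. Then $em\in N^*$, because for $u\in N$ and a generator $v\notin\rho_0$ the vector $eu-h(u)v+v$ lies in $N\cap\{h=e\}$. The form $m$ vanishes on $\sigma_0=\rho_0$ and is not proportional to $h$, so it does not vanish on $W$. Thus $\sigma$ is thin.

\smallskip
\textit{Step 2: reduction to split cores.}
Assume $V\neq\RR h$. Choose $m\in V\setminus\RR h$ with bounded integer values on the generators. Cut $\rho$ by the hyperplanes $m=th$, where $t$ runs through the values of $m/h$ at the generators outside $\rho_0$. Triangulate without new rays and mark each ray by its shortest tame vector. This is a tame subdivision of bounded height. Its maximal cones contain $\rho_0$, and $m/h$ takes at most two values on the other generators of each of them.

Let $\rho'$ be a core of this subdivision. If its depth is less than $j$, it has a good subdivision by induction. If its depth is $j$, its generators span $N_\RR/\lin(\rho_0)$, so exactly two values $t<t'$ occur. Then $\rho'$ is split by $t'h-m$ and $m-th$. By Lemma~\ref{lem:join}, it remains to treat split cores of depth $j$.

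From now on $\rho$ is split of type $a$, and we use a second induction on $a$. There is nothing to prove for $a=1$. We treat the pieces of Construction~\ref{con:dissection} one by one.

\smallskip
\textit{Step 3: the active half.}
Fix a piece $Q$ with facet $F$ between its halves. Say that the active half is $Q^+$; in the other case exchange $p$ and $q$ in this step. Triangulate $\widetilde Q^+$ without new rays and mark the rays by their shortest vectors that are tame for $\rho$. These have bounded height.

We apply Lemma~\ref{lem:depth} for depth $j-1$, with integral positive multiples of $q$ and $p-q$ in the roles of $h$ and $f$. This is allowed: the face $q=0$ of $\rho$ is not vertical, and~\eqref{eq:sign} is Lemma~\ref{lem:pieces}(2). We obtain a subdivision $\widetilde\Phi$ of $\widetilde Q^+$ of bounded height with the following properties:
\begin{itemize}
\item its generators in the walls are tame for $\rho$;
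\item its generators with $q>0$ satisfy $p<q$;
\item its maximal cones of depth at most $j-1$ with respect to $q$ are thin with respect to $q$.
\end{itemize}
Intersect $\widetilde\Phi$ with the half-space $f\geq 0$. The new rays are spanned by vectors $f(v)v'-f(v')v$, where $v,v'$ generate a cone of $\widetilde\Phi$ and $f(v)>0>f(v')$. We mark them by these vectors and triangulate without further rays. The result is a subdivision $\Phi$ of $Q^+$ of bounded height, whose generators in the walls are still tame for $\rho$.

We claim that every maximal cone $\sigma\in\Phi$ of depth $j$ with respect to $h$ is thin. Let $\widetilde\sigma\in\widetilde\Phi$ be the maximal cone containing it. Then $\widetilde\sigma$ has $\dim\rho_0$ generators in $\rho_0$. It also has a generator with $p>q$, which must satisfy $q=0$ and does not lie in $\rho_0$. So the depth of $\widetilde\sigma$ with respect to $q$ is at most $j-1$. The form that makes $\widetilde\sigma$ thin vanishes on $\widetilde\sigma\cap\ker(q)\supseteq\sigma_0$, and the claim follows.

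\smallskip
\textit{Step 4: the passive half.}
By Lemma~\ref{lem:pieces}(3) and $a\geq 2$, the passive half is generated by $F$ and a set $A$ of at most $a-1$ generators of $\rho$. Pulling the elements of $A$ one after another subdivides it into joins of subsets of $A$ with faces of $F$. We subdivide these faces as in $\Phi$. Together with $\Phi$, this gives a marked fan $\Psi$ with support $Q$. Its generators have bounded height, and those in the walls are tame for $\rho$.

Let $\rho'\in\Psi$ be the core of a maximal cone $\sigma$ of depth $j$ in the passive half. If $\rho'$ has depth less than $j$, it has a good subdivision by the first induction. Otherwise it contains all generators of $\sigma$ outside $\rho_0$. These consist of a nonempty subset of $A$ and a nonempty subset of $F\setminus\rho_0$. On the passive half, $|p-q|$ and $\min(p,q)$ are linear forms in $W^\perp$, and they show that $\rho'$ is split of type at most $a-1$. So $\rho'$ has a good subdivision by the second induction.

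We leave the remaining cores of $\Psi$ undivided and apply Lemma~\ref{lem:join}. Using Step~3 and Lemma~\ref{lem:thin}(1) for the active half, we obtain a subdivision $\Psi_Q$ of bounded height in which all maximal cones of depth $j$ are thin. No cone in a wall is vertical, so the generators of $\Psi_Q$ in the walls are tame for $\rho$.

\smallskip
\textit{Step 5: gluing.}
By Lemma~\ref{lem:pieces}(1), the fans $\Psi_Q$ satisfy the hypothesis of Lemma~\ref{lem:glue}. We obtain a subdivision of $\rho$ of bounded height. It is tame on $\partial\rho$, which is covered by walls. Each of its maximal cones of depth $j$ lies, with bounded height, in a maximal cone of depth $j$ of some $\Psi_Q$, and is therefore thin. This proves Proposition~\ref{prop:core}.
\qed

\section{Resolutions with bounded discrepancies}
\label{sec:res}

We now derive the two results announced in the introduction.

\subsection{Toric singularities}

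\begin{theorem}
\label{thm:main}
For each $n$ there is a number $C(n)$ such that every marked complex of dimension at most $n$ has a regular subdivision of height at most $C(n)$.
\end{theorem}

\begin{proof}
We use induction on $n$, the case $n\leq 1$ being clear. In this proof, bounded means bounded in terms of $n$. We first show, for $k=1,\ldots,n$, that there is a subdivision of bounded height with the following property.
\begin{itemize}
\item[$(*_k)$] For each $n$-dimensional cone $\sigma$ there are $k$ independent forms in $N_\sigma^*$ with bounded values on the generators. The first of them, $h$, is nonnegative on~$\sigma$.
\end{itemize}
This property is preserved under subdivisions of bounded height.

As long as an $n$-dimensional cone has an interior lattice vector of height less than one, we subdivide stellarly at this vector. The multiplicities drop, so the process ends with a subdivision of height at most one. By Lemma~\ref{lem:first} it satisfies $(*_1)$.

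Assume $(*_k)$ with $k<n$. By induction on $n$, we subdivide the $(n-1)$-skeleton regularly with bounded height. Fix an $n$-dimensional cone $\sigma$, let $\pi\colon N_\sigma\to\ZZ^k$ be given by its $k$ forms, and put $W:=\ker(\pi_\RR)$. The images of the new generators on $\partial\sigma$ lie in a bounded subset of $\ZZ^k$. So only a bounded number of proper subspaces of $\RR^k$ are spanned by sets of such images. Choose a tame interior vector $z\in\sigma$ of bounded height such that $\pi(z)$ lies in none of them. We subdivide $\sigma$ into the cones $\sigma'=\RR_{\geq 0}z+\tau$, where $\tau$ runs through the regular $(n-1)$-dimensional cones in $\partial\sigma$. There are two cases.

\emph{The cone $\tau$ is vertical.} By Remark~\ref{rem:cramer}, a bounded multiple of the coordinate of $\sigma'$ belonging to $z$ is integral. As $\tau$ is regular, $\sigma'$ has bounded multiplicity. So bounded multiples of all its coordinates are integral, and one of them lies outside $W^\perp$. We leave $\sigma'$ undivided.

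\emph{The cone $\tau$ is not vertical.} Then $\sigma'$ is a core. Indeed, suppose that a facet $\RR_{\geq 0}z+\tau'$ is vertical. Its linear hull then has an image of dimension $k-1$ under $\pi$. By the choice of $z$, the image of $\lin(\tau')$ has dimension $k-2$. Since $\dim\tau'=n-2$, we get $W\subseteq\lin(\tau')\subseteq\lin(\tau)$, a contradiction. We may thus apply Lemma~\ref{lem:depth} to the fan of faces of $\sigma'$, with $j=n$ and $f=-h$. It gives a subdivision of bounded height, tame on $\partial\sigma'$, whose maximal cones are all thin.

In both cases every maximal cone has gained an integral form outside $W^\perp$ with bounded values. Lemma~\ref{lem:glue} glues the subdivisions of all cones $\sigma'$ and the subdivided skeleton, and the result satisfies $(*_{k+1})$.

Having reached $(*_n)$, we subdivide the $(n-1)$-skeleton regularly once more. We extend this to each $n$-dimensional cone by coning from the sum of its generators. The multiplicity of an $n$-dimensional cone divides the determinant of the values of its $n$ forms on its generators. So all multiplicities are now bounded, and Lemma~\ref{lem:stellar} finishes the proof.
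\end{proof}

\begin{corollary}
\label{cor:toric}
Every pointed rational cone in $\RR^n$ with primitive generators $v_1,\ldots,v_r$ has a regular subdivision whose generators lie in $C(n)\cdot\conv(0,v_1,\ldots,v_r)$. Every $\QQ$-Gorenstein toric variety of dimension $n$ has a toric resolution whose exceptional divisors have log discrepancy at most $C(n)$.
\end{corollary}

\begin{proof}
Triangulate the cone or the fan without new rays, mark it by the primitive generators, and apply Theorem~\ref{thm:main}. In the $\QQ$-Gorenstein case, the log discrepancy of a toric divisor is the height of its primitive generator.
\end{proof}

\begin{remark}
The constant has to grow with $n$. In the cone of the singularity $\frac12(1,\ldots,1)$, the vector $(\frac12,\ldots,\frac12)$ belongs to the Hilbert basis, so it is a generator of every regular subdivision. Hence $C(n)\geq n/2$.
\end{remark}

\subsection{Quotient singularities}
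We use two further results. By Jordan's theorem, every finite subgroup of $\GL(n)$ has an abelian normal subgroup of index at most some $J(n)$. By~\cite[Thm~1.2.1]{Te}, reduced noetherian quasi-excellent schemes of characteristic zero have a desingularization that is functorial for regular morphisms; in particular, it commutes with passing to completed local rings.

\begin{theorem}
\label{thm:quot}
For each $n$ there is a number $C'(n)$ such that, for every finite group $G\subseteq\GL(n)$, the quotient $\CC^n/G$ has a resolution whose exceptional divisors have log discrepancy at most $C'(n)$.
\end{theorem}

\begin{proof}
By the Chevalley--Shephard--Todd theorem we may assume that $G$ contains no pseudo-reflections. Let $A\subseteq G$ be an abelian normal subgroup such that $\Gamma:=G/A$ has order at most $J(n)$. The maps $\CC^n\to\CC^n/A\to\CC^n/G$ are \'etale in codimension one.

\emph{Resolving $\CC^n/A$ equivariantly.}
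Let $\CC^n=V_1\oplus\cdots\oplus V_r$ be the decomposition into weight spaces of $A$. They are permuted by $G$. Let $Y$ be the product of the blow-ups of the $V_i$ at their origins, which is a sum of $r$ line bundles over $\prod\PP(V_i)$. Then $Y/A$ is a toric bundle over $\prod\PP(V_i)$. Its fibre is given by the positive orthant in a lattice $N\supseteq\ZZ^r$, and $\Gamma$ acts on $N$ by permuting the coordinates.

Mark the orthant by the standard basis and subdivide it barycentrically twice. The quotient of the resulting fan $\Sigma_1$ by $\Gamma$ is a marked complex. We apply Theorem~\ref{thm:main} to it and pull back. This gives a $\Gamma$-invariant regular fan $\Sigma_2$ of height at most $n^2C(n)$. The corresponding toric bundles form a chain of proper birational $\Gamma$-equivariant morphisms
$$
Z\ \to\ Z_1\ \to\ Y/A\ \to\ \CC^n/A,
$$
with $Z$ smooth and $Z_1$ quasi-projective. Let $D_v\subseteq Z$ be the divisor of a generator $v=(v_1,\ldots,v_r)$ of $\Sigma_2$. It defines the monomial valuation with weight $v_i$ on the coordinates of $V_i$. So its log discrepancy over $\CC^n/A$ is
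$$
a_v\ =\ \sum_i v_i\dim V_i\ \leq\ n^3C(n).
$$
The $D_v$ have simple normal crossings, and all exceptional divisors are among them.

\emph{The quotient $Z/\Gamma$ is a variety.}
Let $\tau\in\Sigma_2$ lie in $\sigma\in\Sigma_1$. The $\Gamma$-orbits of these two cones define invariant open subsets of $Z$ and $Z_1$. Since $\Sigma_1$ is a barycentric subdivision, each $\gamma\in\Gamma$ fixes $\gamma\sigma\cap\sigma$ pointwise. Hence $\gamma\tau\cap\sigma\subseteq\tau$, so the first open subset is affine over the second. Thus $Z$ is covered by invariant quasi-projective open subsets, and $Z/\Gamma$ exists as a variety. It is proper and birational over $\CC^n/G$.

\emph{The remaining singularities.}
Let $X\to Z/\Gamma$ be the functorial desingularization. Let $E\subseteq X$ be a prime divisor that is exceptional over $\CC^n/G$, and let $\nu$ be a valuation of $\CC(Z)$ extending $\operatorname{ord}_E$. Write $a_Z(\nu)$ for its log discrepancy over $Z$, extended homogeneously to multiples of divisorial valuations. The ramification formula, as in the proof of~\cite[Prop.~5.20]{KoMo}, gives
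\begin{equation}
\label{eq:disc}
a(E)\ =\ a_Z(\nu)+\sum_v\,(a_v-1)\,\nu(D_v).
\end{equation}
At most $n$ terms of the sum are nonzero. If $E$ is not exceptional over $Z/\Gamma$, then $\nu=\operatorname{ord}_{D_v}/e$ for some $v$ and some integer $e\geq 1$, so $a(E)\leq a_v$.

Otherwise choose a closed point $z$ in the centre of $\nu$ on $Z$. Its stabilizer $\Gamma_z$ permutes the divisors $D_v$ through $z$. By averaging, we find local equations for them that are permuted up to scalars. We complete them to formal coordinates in which $\Gamma_z$ acts linearly. Since $|\Gamma_z|\leq J(n)$, there are up to isomorphism only finitely many such linear actions with an invariant set of coordinate hyperplanes. The functorial desingularization of each of the finitely many quotients has finitely many exceptional divisors. By functoriality, $a_Z(\nu)$ and the numbers $\nu(D_v)$ therefore lie in a finite set that depends only on $n$. Now~\eqref{eq:disc} gives the assertion.
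\end{proof}

\begin{remark}
We make no claim that the resolutions of Corollary~\ref{cor:toric} and Theorem~\ref{thm:quot} are projective, or that they are isomorphisms over the smooth locus. We have not tried to estimate $C(n)$ and $C'(n)$ from above. It would be interesting to know whether they can be taken polynomial in $n$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AgMu}
S.~Aguzzoli and D.~Mundici.
An algorithmic desingularization of 3-dimensional toric varieties.
\emph{Tohoku Math. J.}, 46:557--572, 1994.

\bibitem{BoGo}
C.~Bouvier and G.~Gonzalez-Sprinberg.
Syst\`eme g\'en\'erateur minimal, diviseurs essentiels et $G$-d\'esingularisations de vari\'et\'es toriques.
\emph{Tohoku Math. J.}, 47:125--149, 1995.

\bibitem{BrGu}
W.~Bruns and J.~Gubeladze.
Unimodular covers of multiples of polytopes.
\emph{Doc. Math.}, 7:463--480, 2002.

\bibitem{BrTh}
W.~Bruns and M.~von Thaden.
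Unimodular triangulations of simplicial cones by short vectors.
\emph{J. Combin. Theory Ser. A}, 150:137--151, 2017.

\bibitem{DRS}
J.~A. De~Loera, J.~Rambau, and F.~Santos.
\emph{Triangulations}.
Springer, Berlin, 2010.

\bibitem{KaLo}
R.~Kannan and L.~Lov\'asz.
Covering minima and lattice-point-free convex bodies.
\emph{Ann. of Math. (2)}, 128:577--602, 1988.

\bibitem{KaSa}
J.-M. Kantor and K.~S. Sarkaria.
On primitive subdivisions of an elementary tetrahedron.
\emph{Pacific J. Math.}, 211:123--155, 2003.

\bibitem{KKMS}
G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat.
\emph{Toroidal embeddings I}, volume 339 of \emph{Lecture Notes in Mathematics}.
Springer, Berlin, 1973.

\bibitem{KoMo}
J.~Koll\'ar and S.~Mori.
\emph{Birational geometry of algebraic varieties}.
Cambridge University Press, Cambridge, 1998.

\bibitem{La}
J.~Lawrence.
Finite unions of closed subgroups of the $n$-dimensional torus.
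In \emph{Applied geometry and discrete mathematics}, pages 433--441. Amer. Math. Soc., Providence, RI, 1991.

\bibitem{SaZi}
F.~Santos and G.~M. Ziegler.
Unimodular triangulations of dilated 3-polytopes.
\emph{Trans. Moscow Math. Soc.}, 74:293--311, 2013.

\bibitem{Se}
A.~Seb\H{o}.
Hilbert bases, Carath\'eodory's theorem and combinatorial optimization.
In \emph{Integer programming and combinatorial optimization}. University of Waterloo Press, 1990.

\bibitem{Te}
M.~Temkin.
Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case.
\emph{Duke Math. J.}, 161:2207--2254, 2012.

\bibitem{Th}
M.~von Thaden.
Polynomial-size vectors are enough for the unimodular triangulation of simplicial cones.
Available on arXiv.

\end{thebibliography}

\end{document}
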